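\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bh}{\mathbf{h}}
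\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}

\title[Unconditional Poisson spacings]
{Unconditional Poisson distribution for gaps between sums of two squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the gaps between sums of two squares, divided by their mean, are
distributed like the gaps of a Poisson process. Freiberg, Kurlberg and
Rosenzweig obtained this under an averaged Hardy--Littlewood hypothesis, which
we remove. The level spacings of a weakly coupled point scatterer on the square
torus are therefore Poissonian as well. The proof also applies to the values of
any primitive positive definite binary quadratic form, and to the norms from any
number field other than $\QQ$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Berry and Tabor \cite{BT} predicted that the high energy levels of a typical
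integrable system look locally like a Poisson process. The levels of the square
billiard and of the square torus are sums of two squares, and their large
multiplicities spoil this prediction. The work of Connors and Keating \cite{CK}
suggests that it is restored when each level is counted once.

Let $S=\{s_1<s_2<\cdots\}$ be the set of positive integers that are sums of two
squares, and put
\[
 N(x)=\#\{n\in S:n\le x\},\qquad H=H(x)=x/N(x).
\]
Thus $H$ is the mean gap up to $x$. Landau \cite{Lan} showed that
$N(x)\sim Cx/\sqrt{\log x}$ for a constant $C>0$. For a set
$\bh=\{h_1,\dots,h_k\}$ of $k$ integers, let
\[
 R_k(\bh;x)=\frac1x\sum_{n\le x}\mathbf 1_S(n+h_1)\cdots\mathbf 1_S(n+h_k).
\]
Freiberg, Kurlberg and Rosenzweig \cite{FKR} conjectured that
$R_k(\bh;x)\sim\mathfrak S_{\bh}H^{-k}$ whenever the singular series
$\mathfrak S_{\bh}$ is nonzero. Their main theorem \cite[Theorem~1.2]{FKR} states
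that $S$ has Poisson statistics, provided that this formula holds for every $k$
on average over shifts of size $H$. We prove the same conclusion with no
hypothesis.

\begin{theorem}\label{thm:main}
Fix integers $m\ge0$ and $r\ge1$, and positive numbers
$\lambda,\lambda_1,\dots,\lambda_r$. Let $x\to\infty$ and $y\sim H(x)$.

\textup{(a)} We have
\[
 \frac1{N(x)}\#\{s_n\le x: s_{n+j}-s_{n+j-1}\le\lambda_jy
 \text{ for }1\le j\le r\}\longrightarrow\prod_{j=1}^r(1-e^{-\lambda_j}).
\]

\textup{(b)} We have
\[
 \frac1x\#\{n\le x:N(n+\lambda y)-N(n)=m\}\longrightarrow
 e^{-\lambda}\frac{\lambda^m}{m!}.
\]
\end{theorem}

Rudnick and Uebersch\"ar \cite{RU} proved that a weakly coupled point scatterer
on a flat two-dimensional torus has the same spacing distribution as the
distinct eigenvalues of the Laplacian. Hence the Poisson law for the point
scatterer on the square torus, derived conditionally in \cite{FKR}, is now
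unconditional. We also obtain asymptotics for moments of the gaps.

\begin{corollary}\label{cor:moments}
For $0<\theta<5/3$ we have
$\sum_{s_n\le x}(s_{n+1}-s_n)^\theta\sim\Gamma(1+\theta)\,xH^{\theta-1}$.
\end{corollary}

The argument uses little that is special to the form $a^2+b^2$.

\begin{theorem}\label{thm:general}
Theorem~\ref{thm:main} remains true, with $N$ and $H$ defined accordingly, if $S$
is replaced by either of the following sets:
\begin{itemize}
\item[(i)] the positive integers represented by a given primitive positive
definite integral binary quadratic form;
\item[(ii)] the positive integers that are norms of algebraic integers of a given
number field $F\ne\QQ$.
\end{itemize}
\end{theorem}

Everything follows from an evaluation of the averaged correlations of all orders.

\begin{proposition}\label{prop:key}
Let $S$ be one of the sets in Theorems~\ref{thm:main} and~\ref{thm:general}. Fix
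$k\ge1$ and bounded intervals $I_1,\dots,I_k\subset(0,\infty)$. As $x\to\infty$,
\[
 \frac1x\int_0^x\#\{(n_1,\dots,n_k)\text{ distinct}:n_j\in S\cap(t+HI_j)\}\,dt
 \longrightarrow|I_1|\cdots|I_k|.
\]
\end{proposition}

\section{Discussion}\label{sec:discussion}

The model for the conditional results is Gallagher's theorem on primes
\cite{Gal}. For sums of two squares, Smilansky \cite{Smi} deduced a Poissonian
second moment from the pair correlation conjecture of \cite{CK}, and \cite{FKR}
treated all moments. David, Devin, Nam and Schlitt \cite{DDNS} studied lower order
terms in the averages of the singular series. Recently Heimrath \cite{Hei} proved
part (b) of Theorem~\ref{thm:general}(i) under a uniform Hardy--Littlewood
hypothesis.

On the unconditional side, Hooley \cite{Hoo} found the order of magnitude of the
sums in Corollary~\ref{cor:moments}. Maynard \cite{May} produced short intervals
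with unusually many sums of two squares, and Kimmel and Kuperberg \cite{KK}
showed that certain patterns of consecutive ones have positive density. The
closest result to ours is that of Matom\"aki and Radziwi\l\l\ \cite{MR}: almost
all intervals of length $\lambda H$ contain about $\lambda$ elements of $S$, as
$\lambda\to\infty$. It is one of our inputs. Walsh \cite{Wal} has proved
asymptotics for binary correlations of divisor functions, and remarks that his
method should extend to pairs of sums of two squares. We use no two-point result
of this kind.

Our proof starts from the sieve. An upper bound sieve overestimates the $k$-point
correlations of sums of two squares by a factor $k^{1/2+o(1)}$ per point
(Lemma~\ref{lem:sieve}). What matters is that this exponent is less than $1$.
Next, if $d$ is composed of primes $1\bmod4$, then $dm\in S$ if and only if
$m\in S$. An interval of length $DH$ at height $Dx$ therefore contains, for each
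such $d\approx D$, a dilated copy of an interval of length $H$ at height $x$. We
choose the $d$ so that an element which lies in one copy lies in very many.

A sparse sample of the elements then determines what each element sees around it,
on average over its copies. So we may exchange its neighbours for those in a
second interval with the same sample (Lemma~\ref{lem:factor}). The exchange can
fail only if the sample predicts prime factors of elements of $S$. This is ruled
out in Lemma~\ref{lem:lists}, the heart of the paper. Such predictions could be
combined, in a still longer interval, into a description of $M$ elements that
saves a factor of almost $M$ per element. That is more than the sieve permits.
It follows that the correlations factor like those of a Poisson process with a
random intensity. Finally, Lemma~\ref{lem:pair} uses \cite{MR} to show that the
intensity is constant.

Several ingredients are borrowed. Dilating a correlation by small primes and
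arguing by entropy goes back to Tao \cite{Tao}, and the resulting divisibility
graphs were studied by Helfgott and Radziwi\l\l\ \cite{HR} and by Pilatte
\cite{Pil}. Integers with unusually many prime factors are used to raise the
degree of such graphs in \cite{OAI} and \cite{Wal}. Our sampling step is modelled
on the compression argument of Katz and Trevisan \cite{KT} for locally decodable
codes, and on the conditioning argument of Raghavendra and Tan \cite{RT}.
Lemma~\ref{lem:pair} uses a vector-valued form of Elliott's dual
Tur\'an--Kubilius inequality \cite{Ell}, and compares scales in the spirit of Tao
and Ter\"av\"ainen \cite{TT}.

We do not prove the conjecture of \cite{FKR} for an individual tuple $\bh$, and we
give no rate of convergence.

\section{Notation}\label{sec:notation}

The letters $p$ and $q$ denote primes, $(m,n)$ is the greatest common divisor,
and $\omega(n)$ is the number of distinct prime factors of $n$. We write
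$|\cdot|$ for the length of an interval or the size of a finite set, and $\PP$
and $\E$ for probability and expectation.

A set of primes \emph{has density $\alpha$} if the sum of $\log p$ over its
elements $p\le t$ is $\alpha t+O(t/\log t)$. The sum of $1/p$ over its elements in
$(u,t]$ is then $\alpha\log(\log t/\log u)+O(1/\log u)$. Given a set $\cP$ of
primes, a \emph{$\cP$-number} is a positive integer all of whose prime factors lie
in $\cP$.

Implied constants may depend on $S$. The parameter $x$ is always chosen last, and
is large in terms of all the others. In particular, any number of estimates
that is bounded independently of $x$ may be assumed to hold simultaneously.

\section{Deducing the theorems from Proposition~\ref{prop:key}}\label{sec:deduce}

Consider the random set $\{(n-t)/H:n\in S,\ n>t\}$. Call it $\xi_x$ when $t$ is
uniform on $[0,x]$, and $\xi_x^0$ when $t$ is uniform on $S\cap[1,x]$. By
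Proposition~\ref{prop:key}, the factorial moment measures of $\xi_x$ converge to
Lebesgue measure on products of intervals. Hence they do so on all bounded Jordan
measurable sets.

The same is true of $\xi_x^0$. To see this, let $\sC\subset(0,\infty)^k$ be
bounded and Jordan measurable, and put
\[
 \sC'=\{(u,u+v_1,\dots,u+v_k):0<u\le1,\ (v_1,\dots,v_k)\in\sC\},
\]
so that $\vol\sC'=\vol\sC$. On integrating over $t$, we find that the mass given
to $\sC'$ by the $(k+1)$st factorial moment measure of $\xi_x$ is
\[
 \frac Hx\sum_{n\in S,\ n\le x}
 \#\{(n_1,\dots,n_k)\in S^k\text{ distinct}:((n_j-n)/H)_j\in\sC\}+O(H^{k+2}/x).
\]
As $H/x=1/N(x)$, the main term is the mass given to $\sC$ by the $k$th factorial
moment measure of $\xi_x^0$.

Thus, for both processes, the counts in finitely many disjoint intervals have in
the limit the joint factorial moments of independent Poisson variables. By the
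method of moments, $\xi_x$ and $\xi_x^0$ converge in distribution to the Poisson
process of intensity $1$ on $(0,\infty)$. The gaps of that process are independent
and exponential, so the statement for $\xi_x^0$ gives part (a). The statement for
$\xi_x$ gives part (b), because replacing $t$ by $\lfloor t\rfloor$ and $H$ by $y$
moves the endpoints of the interval by $o(H)$. This proves
Theorems~\ref{thm:main} and~\ref{thm:general}.

For sums of two squares, Hooley \cite{Hoo} proved that
$\sum_{s_n\le x}(s_{n+1}-s_n)^{\theta}\ll_\theta xH^{\theta-1}$ for
$1\le\theta<5/3$. So the powers of the normalized gaps in
Corollary~\ref{cor:moments} are uniformly integrable, and the corollary follows
from part (a).

We have also shown that, for a bounded convex set $\sC$ contained in
$\{0<v_1<\dots<v_k\}$,
\[
 \sum_{\bh\in y\sC\cap\ZZ^k}R_k(\bh;x)\to\vol\sC,\qquad
 H\sum_{\bh\in y\sC\cap\ZZ^k}R_{k+1}(\{0\}\cup\bh;x)\to\vol\sC.
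\]
In view of \cite[Proposition~1.3]{FKR}, this is the hypothesis of \cite{FKR} for
every such $\sC$ of positive volume.

\section{Preliminaries}\label{sec:prelims}

We use only the following four properties of $S$.
\begin{itemize}
\item[(P1)] $N(x)\sim Cx(\log x)^{-\kappa}$ for some $C>0$ and $0<\kappa<1$.
\item[(P2)] There is a set $\cP$ of primes, of some density $\alpha>0$, such that
$pm\in S\iff m\in S$ for all $p\in\cP$ and $m\ge1$.
\item[(P3)] There is a set $\cN$ of primes, of density $\kappa$ and disjoint from
$\cP$, such that $p\in\cN$, $n\in S$ and $p\mid n$ imply $p^2\mid n$.
\item[(P4)] For every $\eps>0$,
\[
 \lim_{\lambda\to\infty}\limsup_{x\to\infty}\frac1x
 \meas\{t\in[0,x]:|N(t+\lambda H)-N(t)-\lambda|>\eps\lambda\}=0.
\]
\end{itemize}

Property (P4) comes from the following theorem \cite[Corollary~1.1]{MR}. Let
$\mathcal S$ be a set of positive integers that has a multiplicative indicator
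function and contains a set of primes of positive density. Let $g$ be
multiplicative with values in $[-1,1]$, and let
$\delta=\prod_{p\le X,\,p\notin\mathcal S}(1-1/p)$. If $0<\eps<1/1000$ and
$2\le h\le X$, then
\begin{equation}\label{eq:MR}
 \bigg|\frac1h\sum_{\substack{t<n\le t+h/\delta\\ n\in\mathcal S}}g(n)
 -\frac1{X\delta}\sum_{\substack{X<n\le2X\\ n\in\mathcal S}}g(n)\bigg|<\eps
\end{equation}
for all but $O(Xh^{-c})$ integers $t\in[X,2X]$, where $c=c(\eps,\mathcal S)>0$.
By \cite[Theorem~1.4]{MR}, the same holds for $g=1$ and the set of norms from a
number field, with the second term replaced by a positive constant and with
$\delta$ the product over the primes $p\le X$ that are not norms of ideals.

\begin{lemma}\label{lem:props}
The sets in Theorems~\ref{thm:main} and~\ref{thm:general} satisfy
\textup{(P1)--(P4)}.
\end{lemma}

\begin{proof}
For sums of two squares, take $\cP$ and $\cN$ to be the primes that are $1$ and
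$3\bmod4$ respectively. Then (P1) is Landau's theorem, and (P4) follows from
\eqref{eq:MR} with $g=1$, applied on dyadic ranges.

For norms from $F$, let $\cN$ be the set of primes that are not norms of ideals.
By Chebotarev's theorem it has a density $\kappa\in(0,1)$, and (P3) holds.
Property (P1) is Odoni's theorem \cite{Odo}, and (P4) was just quoted. Let $\cP$
consist of the primes that split completely in the normal closure of the narrow
Hilbert class field of $F$. Every prime ideal above $p\in\cP$ has a generator of
norm $+p$, which gives (P2).

Let $f$ be a form as in (i), of discriminant $\Delta$. Its values are the norms of
the invertible integral ideals in one class of the order of discriminant $\Delta$.
So (P2) holds for the primes $p\nmid\Delta$ represented by the principal form, and
(P3) holds for the inert primes, with $\kappa=1/2$. Bernays \cite{Bern} proved
(P1), and also that only $o(x/\sqrt{\log x})$ integers up to $x$ are represented
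by the genus of a form but not by the form itself (see \cite[Section~2]{Hei}).

For (P4), write $n=n_1n_2$, where every prime factor of $n_1$ divides $\Delta$ and
$(n_2,\Delta)=1$. For fixed $n_1$, we have $n\in S$ if and only if $n_2$ is
represented by one of a certain set of classes. By Bernays' second result we may
enlarge this set to a union of genera. The condition on $n_2$ is then detected by
a linear combination of functions $\chi\mathbf 1_{\mathcal S}$, where $\chi$ is a
real Dirichlet character and $\mathcal S$ is the multiplicative set of ideal norms
prime to $\Delta$. Now \eqref{eq:MR} applies. The $n$ with $n_1>T$ form a
proportion of $S$ that tends to $0$ as $T\to\infty$, so they may be discarded by
Markov's inequality.
\end{proof}

From now on $S$ is any set satisfying (P1)--(P4), and
\[
 \sigma=(1-\kappa)/3.
\]
In the next two lemmas $A>0$ is fixed, $Y$ is uniform on $[0,Ax]$, and $Q$ is a
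fixed $\cP$-number. The first lemma says that the primes of $\cP$ divide a random
element of $S$ independently, with their usual probabilities.

\begin{lemma}\label{lem:first}
Let $I\subset(0,\infty)$ be a bounded interval, and let $g(n)$ depend only on
$(n,Q)$. Then
\[
 \lim_{x\to\infty}\E\sum_{n\in S\cap(Y+HI)}g(n)=\frac{|I|}Q\sum_{n=1}^Qg(n).
\]
\end{lemma}

\begin{proof}
By linearity we may take $g(n)=\mathbf 1_{a\mid n}$ with $a\mid Q$. By (P2), there
are $N(t/a)$ multiples of $a$ in $S\cap[1,t]$. So the expectation is
$H|I|(N(Ax/a)+O(H))/(Ax)$, and this tends to $|I|/a$ by (P1).
\end{proof}

\begin{lemma}\label{lem:sieve}
There is a constant $C_0$, depending only on $S$, with the following property. Fix
$k\ge1$, bounded intervals $I_1,\dots,I_k\subset(0,\infty)$ of positive length, and
sets $G_1,\dots,G_k$ of residue classes modulo $Q$. For large $x$,
\[
 \E\,\#\{(n_1,\dots,n_k)\text{ distinct}:n_j\in S\cap(Y+HI_j),\ n_j\bmod Q\in G_j\}
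 \le(C_0k^{1-2\sigma})^k\prod_{j=1}^k\frac{|I_j||G_j|}Q.
\]
\end{lemma}

\begin{proof}
We may assume that each $G_j$ is a single class. Write $n_j=m+h_j$ with
$m=\lfloor Y\rfloor$, and condition on $m\bmod Q$. The $h_j$ are distinct and lie
in fixed classes modulo $Q$, in intervals of length $H|I_j|+O(1)$. There are
$(1+o(1))\prod_j(H|I_j|/Q)$ such tuples. Fix one.

Let $p\in\cN$ satisfy $2k^3<p\le x^{1/(100k)}$ and divide no difference $h_i-h_j$
with $i\ne j$. Then (P3) excludes a proportion $g(p)=k(p-1)/p^2$ of the classes of
$m$ modulo $p^2$. We apply Selberg's sieve \cite[Chapter~7]{FI} with weights
supported on the squarefree products $r\le x^{1/10}$ of these primes. The
remainder terms total $O(x^{3/5})$, so the probability that $m$ survives is at
most
\[
 \frac1G+O(x^{-1/3}),\qquad G=\sum_{r\le x^{1/10}}\prod_{p\mid r}\frac{g(p)}{1-g(p)}.
\]
Form a random $r$ by including each $p$ independently with probability $g(p)$.
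Then $\E\log r\le\frac1{100}\log x+O(k)$, so
$G\prod_p(1-g(p))=\PP(r\le x^{1/10})\ge1/2$. By (P1) and (P3), the survival
probability is therefore at most
\[
 \Big(\frac{C_1(k\log2k)^\kappa}H\Big)^k\prod_{i<j}F(h_i-h_j),\qquad
 F(h)=\prod_{\substack{p\mid h,\ p\in\cN\\ p>2k^3}}e^{k/p},
\]
where $C_1$ depends only on $S$. Note that $(k\log2k)^\kappa\ll k^{1-2\sigma}$.

It remains to average the product over the tuples. By the inequality of the
arithmetic and geometric means, it is enough to bound the average of
\[
 F(h_i-h_j)^{k^2}\le\sum_{r\mid h_i-h_j}\frac{(2k^3)^{\omega(r)}}r,
\]
where $r$ now runs over squarefree products of primes of $\cN$ exceeding $2k^3$.
Such $r$ are prime to $Q$. The proportion of tuples with $r\mid h_i-h_j$ tends to
$1/r$ as $x\to\infty$. It is also $O(1/r)$ uniformly in $r$ and $x$, because
$h_i\ne h_j$. By dominated convergence, the average of the right side tends to a
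limit that is at most $\prod_{p>2k^3}(1+2k^3/p^2)\le e$.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:proof}

\subsection{A long interval}\label{sec:setup}

Fix $\lambda>0$ and $0<\gamma<1/10$, and let $K$ be a large integer. In
Sections~\ref{sec:setup}--\ref{sec:factor}, $o(1)$ denotes a quantity that tends
to $0$ when first $x\to\infty$ and then $K\to\infty$. Put
\[
 \cQ=\{q\in\cP:K^{90}<\log q\le K^{91}\},\qquad
 L=\sum_{q\in\cQ}\frac1q=\alpha\log K+o(1).
\]
Let $e_j$ be the sum of $1/v$ over the products $v$ of $j$ distinct primes of
$\cQ$. Then $(j+1)e_{j+1}\le Le_j$, and $K!\,e_K\ge(L-Ke^{-K^{90}})^K\ge1$.

The products of $K$ distinct primes of $\cQ$ lie in $[e^{K^{91}},e^{K^{92}}]$.
This range is covered by $2K^{93}$ intervals of the form $(D,(1+1/K)D]$. Choose one
that contributes at least $e_K/(2K^{93})$ to $e_K$, and let $\cD$ be the set of
these products that lie in it. Then
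\begin{equation}\label{eq:Dsize}
 |\cD|\ge\frac{De_K}{2K^{93}},\qquad e^{K^{90}}\le|\cD|\le e^{K^{92}}.
\end{equation}

Let $Y$ be uniform on $[0,Dx]$, and put
\[
 \cW(Y)=S\cap(Y,Y+\lambda DH].
\]
For $d\in\cD$, let $N_d(Y)$ be the number of multiples of $d$ in $\cW(Y)$. By
Lemma~\ref{lem:sieve}, each moment of $N_d(Y)$ is bounded independently of $K$ and
$d$.

Let $v(n)$ be the largest divisor of $n$ composed of primes of $\cQ$. We call $n$
\emph{regular} if $v(n)$ is squarefree, is divisible by some element of $\cD$, and
satisfies $|\omega(v(n))-K-L|\le\gamma L$. Finally, put
\[
 V=|\cD|K^{-(1-2\gamma)L},\qquad\Theta=|\cD|K^{-(1+3\gamma)L}.
\]
Both exceed $1$, by \eqref{eq:Dsize}.

\begin{lemma}\label{lem:regular}
\textup{(a)} A regular $n$ has at most $K^{(1+2\gamma)L}$ divisors in $\cD$.

\textup{(b)} Uniformly for $d\in\cD$, the expected number of irregular multiples
of $d$ in $\cW(Y)$ is $o(1)$.

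\textup{(c)} The expected number of regular elements of $\cW(Y)$ is at most $V/K$.
\end{lemma}

\begin{proof}
For (a), note that $\binom{K+s}s\le(2K)^s$. For (b), apply Lemma~\ref{lem:first}.
The cofactor $n/d$ is divisible by a prime factor of $d$, or by some $q^2$ with
$q\in\cQ$, with probability $o(1)$. Its number of prime factors in $\cQ$ has mean
$L$ and variance at most $L$, so Chebyshev's inequality applies. The expectation
in (c) is at most
\[
 2\lambda D\sum_{s\ge(1-\gamma)L}e_{K+s}
 \le2\lambda De_K\sum_{s\ge(1-\gamma)L}(L/K)^s
 \ll_\lambda K^{93}|\cD|(L/K)^{(1-\gamma)L},
\]
by \eqref{eq:Dsize}. This is less than $V/K$ for large $K$.
\end{proof}

\subsection{Prime factors cannot be predicted}

The next lemma concerns guesses $(d,q)$ that $dq$ divides an element of $\cW(Y)$.
It says that a short list of guesses, made from limited information about $Y$, is
almost always useless.

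\begin{lemma}\label{lem:lists}
Assign measurably to each $Y$ a set $\cL(Y)\subseteq\cD\times\cQ$ of size at most
$K^{100}|\cD|$, in such a way that at most $e^\Theta$ different sets occur. Say
that $(d,n)$ is \emph{listed} if $n\in\cW(Y)$ is regular and $dq\mid n$ for some
$q$ with $(d,q)\in\cL(Y)$. Then the expected number of listed pairs is $o(|\cD|)$,
uniformly in the assignment.
\end{lemma}

\begin{proof}
Fix $\beta>0$ and suppose that the expectation is at least $\beta|\cD|$. We derive
a contradiction for large $K$ and $x$. Put $\beta_1=\beta/(30\lambda)$. We choose
large integers $z$, $J$ and $U$, in this order, depending only on $S$, $\lambda$
and $\beta$. In particular we require that
\begin{equation}\label{eq:J}
 2J\,2^{-\sigma J/2}e^{3z/2}\le\beta_1.
\end{equation}

\smallskip\noindent
\emph{Step 1: narrow ranges of larger primes.}
Let $\ell$ be one of the numbers $2^uK^{100}$ with $1\le u\le U$. For $i>J$ put
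$z_i=(4/3)^{i-J-1}z$. Let $R$ be the largest index with
$\ell e^{-z_{R+1}}\ge K^{91}$, so that $R=J+O(\log\log K)$. Define
\begin{align*}
 \cB_i&=\{p\in\cP:(1+(i-1)/J)\ell<\log p\le(1+i/J)\ell\}&&(1\le i\le J),\\
 \cB_i&=\{p\in\cP:\ell e^{-z_{i+1}}<\log p\le\ell e^{-z_i}\}&&(J<i\le R).
\end{align*}
These sets are disjoint from each other and from $\cQ$. Let
$L_i=\sum_{p\in\cB_i}1/p$, and let $\omega_i(n)$ be the number of prime factors of
$n$ in $\cB_i$. Put
\[
 W'_\ell=\prod_{i\le J}\frac{\omega_i}{L_i},\qquad
 W''_\ell=\prod_{J<i\le R}\frac{\omega_i}{L_i},\qquad
 W=\frac1U\sum_\ell W'_\ell W''_\ell.
\]

Suppose for the moment that each prime $p$ divides $n$ independently with
probability $1/p$. Then $\omega_i/L_i$ has mean $1$ and second moment at most
$1+1/L_i$. We have $L_i\gg_J1$ for $i\le J$, and $L_i\gg z_i$ for $i>J$. So the
$W'_\ell$ are independent with mean $1$ and variance $O_J(1)$. Each $W''_\ell$ is
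independent of $W'_\ell$, with mean $1$ and variance $O(1/z)$. Hence
$\E|W-1|=O_J(U^{-1/2})+O(z^{-1/2})$, which we make smaller than
$\beta/(3\lambda)$. By Lemma~\ref{lem:first}, it follows that
\begin{equation}\label{eq:Wlisted}
 \E\sum_{(d,n)\text{ listed}}W(n)\ge\tfrac12\beta|\cD|.
\end{equation}

Split each $\cB_i$ into ranges $\cR_i=\cP\cap(e^{\ell_i},e^{\ell_i+\theta_i}]$
with $K^{-6}\le\theta_i\le2K^{-6}$. Since $\cP$ has density $\alpha$ and
$K^{91}\le\ell_i\le2\ell$, we have
\[
 K^{-107}\le\sum_{p\in\cR_i}\frac1p\le K^{-96}.
\]
Given $\ell$ and one range $\cR_i$ for each $i$, let $b$ run over the products of
one prime from each $\cR_i$, and put $\phi=\sum_b1/b$. Then $W(n)$ is a convex
combination, over all these choices, of the functions $\phi^{-1}\#\{b:b\mid n\}$.
By \eqref{eq:Wlisted}, we can fix a choice for which
\begin{equation}\label{eq:profile}
 \E\,\#\{(d,n,b):(d,n)\text{ listed},\ b\mid n\}\ge\tfrac12\beta\phi|\cD|.
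\end{equation}
Note that $\phi\ge K^{-107R}=K^{-o(L)}$.

Put $r_i=1$ for $i\le J$, and $r_i=\lceil e^{z_i/2}\rceil$ for $J<i\le R$. Also put
\[
 \Sigma=\sum_{i\le J}\ell_i\in[J\ell,2J\ell],\qquad
 \tau=\prod_{i\le R}(r_i+1),\qquad\ell_{R+1}=K^{90}.
\]
For the rest of the proof, the constants in terms $O(\ell)$ are absolute. We have
$\sum_{J<j<i}z_j=3(z_i-z)$ and $e^{z_{R+1}}\le2^UK^9$. Therefore
\begin{equation}\label{eq:sizes}
 \tau\le K^{14},\qquad\sum_{i\le R}r_i\le K^4,\qquad
 \sum_{J<i\le R}r_i\ell_i\le2\ell\sum_{i>J}e^{-z_i/2}=O(\ell).
\end{equation}
Moreover,
\begin{equation}\label{eq:chain}
 \ell_i\prod_{J<j<i}(r_j+1)\ge e^{-3z/2}\ell\qquad(J<i\le R+1).
\end{equation}
Indeed, the product is at least $e^{3(z_i-z)/2}$. For $i\le R$ we have
$\ell_i\ge\ell e^{-4z_i/3}$. For $i=R+1$, the maximality of $R$ gives
$e^{3z_{R+1}/2}=e^{9z_{R+2}/8}>K^{81/8}$, and $K^{90+81/8}>\ell$.

\smallskip\noindent
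\emph{Step 2: a longer interval.}
Let $\cD^*$ be the set of products of $r_i$ distinct primes from each $\cR_i$, and
let $\cA$ be the set of products of $r_i+1$ distinct primes from each $\cR_i$.
Every $a\in\cA$ has exactly $\tau$ divisors in $\cD^*$. With
$D^*=\exp(\sum_{i\le R}r_i\ell_i)$, the bounds \eqref{eq:sizes} give
\begin{equation}\label{eq:star}
 \cD^*\subset[D^*,2D^*],\qquad|\cD^*|\le e^{\Sigma+O(\ell)},\qquad
 |\cA|\le|\cD^*|e^{\Sigma+O(\ell)},\qquad\min\cA\ge D^*e^\Sigma.
\end{equation}
Let $Y^*$ be uniform on $[0,2D^*Dx]$, and put
\begin{align*}
 \cW^*&=S\cap(Y^*,Y^*+2\lambda D^*DH],\\
 \cL^*&=\{(d^*,d,q):d^*\in\cD^*,\ Y^*/d^*\le Dx,\ (d,q)\in\cL(Y^*/d^*)\}.
\end{align*}
A \emph{flag} is a triple $(d,a,n)$ in which $n\in\cW^*$ is regular, $d\in\cD$
divides $n$, and $a\in\cA$ is the largest divisor of $n$ composed of primes of
$\bigcup_i\cR_i$. A divisor $d^*\in\cD^*$ of $a$ is \emph{listed} for this flag if
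$(d^*,d,q)\in\cL^*$ for some $q$ with $dq\mid n$.

Fix $d^*\in\cD^*$. With probability at least $1/2$ the number $Y=Y^*/d^*$ lies in
$[0,Dx]$, and it is then uniform there. By (P2) we have
$d^*\cW(Y)\subseteq\cW^*$. A triple $(d,n,b)$ counted in \eqref{eq:profile} thus
gives a flag $(d,bd^*,nd^*)$ for which $d^*$ is listed, unless $(b,d^*)>1$ or $n/b$
has a prime factor in $\bigcup_i\cR_i$. By Lemma~\ref{lem:first}, the expected
number of these exceptions is $o(\phi|\cD|)$. Summing over $d^*$, we find that the
expected number of pairs consisting of a flag and a listed divisor is at least
$\frac15\beta\phi|\cD||\cD^*|$.

On the other hand $\tau\sum_{a\in\cA}1/a\le\phi|\cD^*|/D^*$, so the expected number
of flags is at most $3\lambda\phi|\cD||\cD^*|/\tau$. Call a flag \emph{rich} if it
has at least $\beta_1\tau$ listed divisors. The expected number of rich flags is
then at least $\beta\phi|\cD||\cD^*|/(10\tau)$. By Lemma~\ref{lem:regular}(a),
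each $n$ occurs in at most $K^{(1+2\gamma)L}$ flags. Hence the number $X$ of
$n\in\cW^*$ that occur in a rich flag satisfies
\[
 \E X\ge|\cD||\cD^*|K^{-(1+2\gamma+o(1))L}\ge2M,\qquad
 \text{where }M=\lceil\Theta|\cD^*|\rceil.
\]
We also have $X\le\sum_{d,d^*}\#\{n\in\cW^*:dd^*\mid n\}$, so
$(\E X^2)^{1/2}\ll_\lambda|\cD||\cD^*|$ by Lemma~\ref{lem:sieve}. Since
$M\le\E X\mathbf 1_{X\ge M}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:lower}
 \PP(X\ge M)\ge K^{-3L}.
\end{equation}

\smallskip\noindent
\emph{Step 3: few candidates are covered.}
A \emph{candidate} is a triple $(d,c,a)$ with $d\in\cD$, $a\in\cA$, and $c$ a
product of at most $2L$ distinct primes of $\cQ$. We say that a set
$\cT\subseteq\cD^*\times\cD\times\cQ$ \emph{covers} the candidate if at least
$\beta_1\tau$ divisors $d^*$ of $a$ satisfy $(d^*,d,q)\in\cT$ for some $q\mid c$.
Let $\cO$ be the set of $(d^*,d,q)$ such that $d^*dq$ divides an element of
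$\cW^*$. We claim that, for each fixed candidate,
\begin{equation}\label{eq:cover}
 \PP(\cO\text{ covers }(d,c,a))\le\exp(-(1-\sigma)\Sigma+K^{12}).
\end{equation}

Consider the $n\in\cW^*$ that are divisible by $d^*dq$ for some $d^*\in\cD^*$
dividing $a$ and some $q\mid c$. For each of them choose such a $q$, and call
$(q,(n,a))$ the \emph{type} of $n$. There are at most
$2L\prod_i(r_i+2)\le K^{15}$ types. Let $I$ be the set of $i\le R$ for which some
prime of $a$ in $\cR_i$ does not divide $n$. There is exactly one such prime for
each $i\in I$. Define the \emph{share} and the \emph{cost} of $n$ by
\[
 \mu=\prod_{i\in I}\frac1{r_i+1},\qquad
 w=K^{90}+\sum_{i\le R,\ i\notin I}\ell_i.
\]
Both depend only on the type. Exactly $\mu\tau$ of the divisors $d^*$ of $a$ divide
$n$. Also, $n$ is a multiple of $dq\cdot(n,a)$, and this number is at least
$DD^*e^w$.

Suppose that $w<(1-\sigma)\Sigma$. Then $I$ contains more than $\sigma J/2$ of the
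indices $i\le J$. Let $i\le R+1$ be the least positive integer not in $I$, so that
$w\ge\ell_i$. If $i\le J$, then $w\ge\ell$ and $\mu\le2^{-\sigma J/2}$. If $i>J$,
then \eqref{eq:chain} gives $\mu\le2^{-J}e^{3z/2}\ell_i/\ell$. In both cases, by
\eqref{eq:J},
\[
 \mu\le2^{-\sigma J/2}e^{3z/2}w/\ell\le\beta_1w/\Sigma.
\]

If $\cO$ covers the candidate, then the shares add up to at least $\beta_1$. So
either some cost is at least $(1-\sigma)\Sigma$, or the costs add up to at least
$\Sigma$. Every cost is at least $K^{90}$. In either case, therefore, there are
$j\le K^{11}$ distinct elements whose total cost is at least $(1-\sigma)\Sigma$. By
Lemma~\ref{lem:sieve} and a union bound over their types, this has probability at
most
\[
 \sum_{j\le K^{11}}(K^{15}\cdot C_0j\cdot2\lambda)^je^{-(1-\sigma)\Sigma},
\]
which proves \eqref{eq:cover}.

By \eqref{eq:Dsize} and \eqref{eq:star}, there are at most
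$|\cD^*|e^{\Sigma+O(\ell)}\le Me^{\Sigma+O(\ell)}$ candidates. So Markov's
inequality provides a number
\[
 M'=Me^{\sigma\Sigma+O(\ell)}
\]
such that, with probability at least $1-e^{-\ell}$, the set $\cO$ covers at most
$M'$ candidates.

\smallskip\noindent
\emph{Step 4: a union bound.}
Suppose that $X\ge M$ and that $\cO$ covers at most $M'$ candidates. Choose rich
flags $(d_j,a_j,n_j)$, $1\le j\le M$, with distinct $n_j$. For each $j$ and each
listed divisor $d^*$ of the $j$th flag, choose a triple $(d^*,d_j,q)\in\cL^*$ with
$d_jq\mid n_j$. These triples form a set $\cT\subseteq\cL^*\cap\cO$ of size at most
$\tau M$. It covers each of the candidates $(d_j,v(n_j)/d_j,a_j)$. Being a subset
of $\cO$, it covers at most $M'$ candidates in all.

We count the possibilities, without reference to $Y^*$. There are at most
$(e^\Theta+1)^{|\cD^*|}\le e^{2M}$ possible sets $\cL^*$. Each has size at most
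$K^{100}|\cD||\cD^*|\le K^{2L}M$. So each has at most
\[
 (eK^{2L})^{\tau M}\le e^{\ell M}
\]
subsets $\cT$ of size at most $\tau M$. If $\cT$ covers at most $M'$ candidates,
then the number of multisets of $M$ of them is at most
\[
 (e(M'+M)/M)^M=\exp(M(\sigma\Sigma+O(\ell))).
\]

Fix one of the resulting multisets of candidates $(d_j,c_j,a_j)$. By
\eqref{eq:Dsize} and \eqref{eq:star} we have $d_ja_j\ge DD^*e^\Sigma$ and
$M\le e^{\Sigma+O(\ell)}$. Apply Lemma~\ref{lem:sieve} with $k=M$, which does not
depend on $x$ once the ranges $\cR_i$ are fixed. The probability that $\cW^*$
contains distinct $n_1,\dots,n_M$ with $d_ja_j\mid n_j$ is at most
\[
 (C_0M^{1-2\sigma}\cdot2\lambda e^{-\Sigma})^M\le\exp(M(-2\sigma\Sigma+O(\ell))).
\]
Altogether,
\[
 \PP(X\ge M)\le e^{-\ell}+\exp(M(-\sigma\Sigma+O(\ell))).
\]
Recall that $\Sigma\ge J\ell$ and that the implied constant is absolute. If $J$ is
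large enough, the right side is at most $2e^{-\ell}$. As $\ell\ge K^{100}$, this
contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Factoring the correlations}\label{sec:factor}

Fix a squarefree $\cP$-number $Q$. A \emph{box} is a pair $B=(I,G)$, where
$I\subset(0,\infty)$ is a bounded interval and $G$ is a set of divisors of $Q$. For
a tuple $\bB=(B_1,\dots,B_j)$ of boxes $B_i=(I_i,G_i)$, put
\[
 \cM_x(\bB)=\frac1x\int_0^x\#\{(m_1,\dots,m_j)\text{ distinct}:
 m_i\in S\cap(t+HI_i),\ (m_i,Q)\in G_i\}\,dt.
\]
We identify a box with a tuple of length one. We identify an interval $I$ with the
box in which $G$ contains every divisor of $Q$.

\begin{lemma}\label{lem:factor}
Fix a finite set $\sB$ of boxes, an integer $k\ge1$, and $\eps>0$. For all large
$x$ there are random variables $\Lambda(\bB)$ on a common probability space,
indexed by the tuples of at most $k$ boxes from $\sB$, such that
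\[
 |\cM_x(\bB)-\E\Lambda(\bB)|\le\eps,\qquad
 |\cM_x(B_0,\bB)-\E\Lambda(B_0)\Lambda(\bB)|\le\eps
\]
for all such $\bB$ and all $B_0\in\sB$. The second moments of the $\Lambda(\bB)$
are bounded independently of $x$ and $\eps$.
\end{lemma}

\begin{proof}
Choose $\lambda$ so that all the intervals lie in $(0,\lambda]$. Use the notation
of Section~\ref{sec:setup} with $\gamma=1/(100k)$, and take $K$ so large that no
prime of $\cQ$ divides $Q$. Say that $n\in\cW(Y)$ \emph{lies in} the box $(I,G)$ if
$n\in Y+DHI$ and $(n,Q)\in G$. For $d\in\cD$, let $T_d(\bB;Y)$ count the tuples of
distinct multiples of $d$ in $\cW(Y)$ whose $i$th entry lies in $B_i$ for each $i$.
Uniformly in $d$, and for tuples of length up to $k+1$, we have
\begin{equation}\label{eq:dilate}
 \E T_d(\bB;Y)=\cM_x(\bB)+o(1).
\end{equation}
To see this, divide by $d$ and use (P2). We obtain the definition of $\cM_x(\bB)$,
except that the intervals and the range of $t$ are scaled by $D/d=1+O(1/K)$. By
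Lemma~\ref{lem:sieve} the first change costs $O(1/K)$. By the same lemma and the
Cauchy--Schwarz inequality, the second costs $O(K^{-1/2})$.

\smallskip\noindent
\emph{Sampling.}
Call $Y$ \emph{good} if $\cW(Y)$ has at most $V$ regular elements and
$N_d(Y)\le K^{93}$ for every $d\in\cD$. For $j=K^{93}$, Lemma~\ref{lem:sieve} gives
\[
 \PP(N_d(Y)\ge j)\le(C_0\lambda j^{1-2\sigma})^j/j!\le e^{-j}.
\]
By \eqref{eq:Dsize} and Lemma~\ref{lem:regular}(c), $Y$ is good with probability
$1-o(1)$.

Let $v$ be a regular integer with $v(v)=v$. There are at most $e^{2K^{92}}$ of
these. For a tuple $\bB$ of length $j\le k$, put
\[
 \rho_Y(v,\bB)=\sum_{d\in\cD}\#\{(n_1,\dots,n_j)\text{ distinct}:
 n_i\in\cW(Y)\text{ regular},\ n_i\text{ lies in }B_i,\ (n_i,v)=d\}.
\]
Fix a good $Y$. Retain each regular element of $\cW(Y)$ independently with
probability $\eta=K^{-L/(4k)}$. Define $\hat\rho(v,\bB)$ to be $\eta^{-j}$ times the
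same sum, restricted to retained elements. Its expectation is $\rho_Y(v,\bB)$.

The terms belonging to different $d$ involve disjoint sets of elements, because
$n$ determines $(n,v)$. So they are independent. At most $K^{(1+2\gamma)L}$ of them
can be nonzero, and each lies in $[0,(K^{93}/\eta)^k]$. By Hoeffding's inequality,
\[
 \PP\big(|\hat\rho(v,\bB)-\rho_Y(v,\bB)|>K^{(1-3\gamma)L}\big)
 \le2\exp\big(-2K^{(1/2-8\gamma)L-186k}\big)\le e^{-K^{93}}.
\]
At most $2\eta V$ elements are retained with probability at least $1/2$. Hence some
sample of at most $2\eta V$ elements satisfies
$|\hat\rho(v,\bB)-\rho_Y(v,\bB)|\le K^{(1-3\gamma)L}$ for all $v$ and $\bB$. Take
the lexicographically first such sample.

Label each sampled $n$ by $v(n)$ and by the set of boxes in which it lies. Let
$Z(Y)$ be the multiset of labels. If $Y$ is not good, let $Z(Y)$ be a special
symbol. Then $Z$ is piecewise constant. Since $\eta V=|\cD|K^{-(1+23\gamma)L}$, it
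takes at most $\exp(K^{93}\eta V)+1\le e^\Theta$ values. The function $\hat\rho$ is
determined by $Z(Y)$. So if $Y$ is good and $Z(Y')=Z(Y)$, then
\begin{equation}\label{eq:close}
 |\rho_Y(v,\bB)-\rho_{Y'}(v,\bB)|\le2K^{(1-3\gamma)L}\qquad
 \text{for all $v$ and $\bB$}.
\end{equation}

\smallskip\noindent
\emph{Exchanging neighbours.}
For each value $\zeta$ that $Z$ takes with positive probability, draw $y_\zeta$ from
the distribution of $Y$ conditional on $Z=\zeta$. Do this independently of $Y$, and
put $Y'=y_{Z(Y)}$. Given $Z$, the variables $Y$ and $Y'$ are independent and
identically distributed. Let $d$ be uniform on $\cD$ and independent of everything
else, and define
\[
 \Lambda(\bB)=\E\big(T_d(\bB;Y)\mid d,Z\big).
\]
The second moment of $\Lambda(\bB)$ is bounded by Jensen's inequality, and its mean
is given by \eqref{eq:dilate}. Also
$\E\Lambda(B_0)\Lambda(\bB)=\E\,T_d(B_0;Y)T_d(\bB;Y')$. It remains to prove that
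\begin{equation}\label{eq:exchange}
 \sum_{d\in\cD}\E\,T_d(B_0,\bB;Y)=\sum_{d\in\cD}\E\,T_d(B_0;Y)T_d(\bB;Y')+o(|\cD|).
\end{equation}

For good $Y$, sum \eqref{eq:close} over $v=v(n_0)$, where $n_0$ runs over the
regular elements of $\cW(Y)$ that lie in $B_0$. There are at most $V$ of them, so
\begin{equation}\label{eq:summed}
 \sum_{n_0}\rho_Y(v(n_0),\bB)=\sum_{n_0}\rho_{Y'}(v(n_0),\bB)+O(|\cD|K^{-\gamma L}).
\end{equation}
Write each side as a sum over $d$, using the definition of $\rho$. Let
$\mathcal E_d$ be the event that at least one of the following occurs:
\begin{itemize}
\item[(i)] $Y$ is not good;
\item[(ii)] $\cW(Y)$ or $\cW(Y')$ contains an irregular multiple of $d$;
\item[(iii)] for some $q\in\cQ$, $dq$ divides two distinct elements of $\cW(Y)$;
\item[(iv)] for some $q\in\cQ$, $dq$ divides an element of $\cW(Y)$ and an element
of $\cW(Y')$.
\end{itemize}
Outside $\mathcal E_d$, the $d$th term on the left of \eqref{eq:summed} is
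$T_d(B_0,\bB;Y)$. Here the condition $(n_i,v(n_0))=d$ excludes $n_i=n_0$, since
$v(n_0)\ne d$. Likewise, the $d$th term on the right is $T_d(B_0;Y)T_d(\bB;Y')$. On
$\mathcal E_d$ all these quantities are at most $(N_d(Y)+N_d(Y'))^{k+1}$, which has
bounded second moment. By the Cauchy--Schwarz inequality, \eqref{eq:exchange}
follows once we know that $\sum_d\PP(\mathcal E_d)=o(|\cD|)$.

We have already seen that (i) and (ii) have probability $o(1)$. By
Lemma~\ref{lem:sieve}, (iii) has probability $O(\sum_{q\in\cQ}q^{-2})=o(1)$. For
(iv), condition on all the $y_\zeta$. For good $Y$, let $\cL(Y)$ be the set of
$(d,q)\in\cD\times\cQ$ such that $dq$ divides a regular element of $\cW(Y')$. For
other $Y$, let it be empty. Then $\cL(Y)$ depends only on $Z(Y)$, and
$|\cL(Y)|\le2LK^{93}|\cD|$. If (iv) occurs but (i) and (ii) do not, then some pair
$(d,n)$ is listed. By Lemma~\ref{lem:lists}, the expected number of $d$ for which
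this happens is $o(|\cD|)$. This proves \eqref{eq:exchange}, and the lemma follows
on taking $K$ large.
\end{proof}

\subsection{The pair correlation}

\begin{lemma}\label{lem:pair}
For every bounded interval $I\subset(0,\infty)$ we have $\cM_x(I,I)\to|I|^2$ as
$x\to\infty$.
\end{lemma}

\begin{proof}
By translating $t$ we may assume that $I=(0,\lambda]$. For rational $A>0$, put
\[
 \Phi_x(A)=\frac1{\lambda^2A^3x}\int_0^{Ax}\nu(t)(\nu(t)-1)\,dt,\qquad
 \nu(t)=N(t+\lambda AH)-N(t).
\]
By Lemma~\ref{lem:sieve}, $\limsup_x\Phi_x(A)\ll1$ uniformly in $A$. So any sequence
of $x$ tending to infinity has a subsequence along which $\Phi_x(A)$ tends to a
limit $\Phi(A)$ for every rational $A>0$. We must show that $\Phi(1)=1$.

Clearly $A^3\Phi(A)$ is nondecreasing. By Lemma~\ref{lem:sieve}, the fourth moment
of $\nu(t)/(\lambda A)$ over $t\in[0,Ax]$ is bounded when $\lambda A\ge1$. Together
with (P4), this gives
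\begin{equation}\label{eq:infinity}
 \Phi(A)\to1\qquad(A\to\infty).
\end{equation}

Fix $A$ and a squarefree $\cP$-number $Q$. For $e\mid Q$, put
\[
 B_e=((0,\lambda A],\{e\}),\qquad
 \pi(e)=\prod_{p\mid e}\frac1p\prod_{p\mid Q/e}\Big(1-\frac1p\Big).
\]
Then $\cM_{Ax}(B_e)\to\lambda A\pi(e)$ by Lemma~\ref{lem:first}. Pass to a further
subsequence along which the limits
\[
 c(e,e')=\lim\frac{\cM_{Ax}(B_e,B_{e'})}{(\lambda A)^2\pi(e)\pi(e')}-1
\]
exist. By Lemma~\ref{lem:factor}, $c$ is a limit of covariance matrices. So
$c(e,e')=\langle\xi_e,\xi_{e'}\rangle$ for some vectors $\xi_e$ in a Euclidean
space. By Lemma~\ref{lem:sieve}, $\|\xi_e\|\ll1$ uniformly in $A$, $Q$ and $e$. Put
\[
 \xi=\sum_{e\mid Q}\pi(e)\xi_e,\qquad
 \xi^{(p)}=p\sum_{e\mid Q,\ p\mid e}\pi(e)\xi_e\quad(p\mid Q).
\]
Since $H(Ax)\sim H(x)$, we have $\|\xi\|^2=\Phi(A)-1$. Dividing the multiples of
$p$ by $p$ and using (P2), we find in the same way that
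$\|\xi^{(p)}\|^2=\Phi(A/p)-1$. In particular $\Phi\ge1$. Write
$\psi=(\Phi-1)^{1/2}$.

The functions $e\mapsto(p\mathbf 1_{p\mid e}-1)/\sqrt{p-1}$ are orthonormal with
respect to $\pi$. By Bessel's inequality,
\[
 \sum_{p\mid Q}\frac{\|\xi^{(p)}-\xi\|^2}{p-1}\le\sum_{e\mid Q}\pi(e)\|\xi_e\|^2\ll1.
\]
As $Q$ is arbitrary, we conclude that, for every rational $A>0$,
\begin{equation}\label{eq:elliott}
 \sum_{p\in\cP}\frac{(\psi(A/p)-\psi(A))^2}p<\infty.
\end{equation}

Fix $A$ and $\eps>0$. For a large integer $j$, consider the primes
\[
 p\in\cP\cap(e^{\eps(j+1)},e^{\eps(j+2)}],\qquad
 p'\in\cP\cap(Ae^{\eps j},Ae^{\eps(j+1)}].
\]
They satisfy $1/p\le A/p'\le e^{2\eps}/p$, and so
$\Phi(1/p)\le e^{6\eps}\Phi(A/p')$. The sum of the reciprocals of the primes in
either range is $\gg_{A,\eps}1/j$, and $\sum_j1/j$ diverges. Applying
\eqref{eq:elliott} at $1$ and at $A$, we find a sequence of $j$, with corresponding
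$p$ and $p'$, along which both $\psi(1/p)\to\psi(1)$ and $\psi(A/p')\to\psi(A)$.
Hence $\Phi(1)\le e^{6\eps}\Phi(A)$. Letting $\eps\to0$ and $A\to\infty$, we obtain
$\Phi(1)\le1$ from \eqref{eq:infinity}. Thus $\Phi(1)=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We show by induction on $k$ that $\cM_x(I_1,\dots,I_k)\to|I_1|\cdots|I_k|$. The
case $k=1$ is contained in Lemma~\ref{lem:first}. Let $I_0$ be a further interval,
and apply Lemma~\ref{lem:factor} with $Q=1$ and $\sB=\{I_0,\dots,I_k\}$. By
Lemmas~\ref{lem:first} and~\ref{lem:pair}, for large $x$ we have
\[
 \E(\Lambda(I_0)-|I_0|)^2=\cM_x(I_0,I_0)-2|I_0|\cM_x(I_0)+|I_0|^2+O(\eps)=O(\eps).
\]
The second moment of $\Lambda(I_1,\dots,I_k)$ is bounded. So the Cauchy--Schwarz
inequality gives
\begin{align*}
 \cM_x(I_0,\dots,I_k)&=\E\Lambda(I_0)\Lambda(I_1,\dots,I_k)+O(\eps)\\
 &=|I_0|\,\cM_x(I_1,\dots,I_k)+O(\sqrt\eps).
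\end{align*}
As $\eps$ is arbitrary, the induction is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bern} P.~Bernays, \emph{\"Uber die Darstellung von positiven, ganzen
Zahlen durch die primitiven, bin\"aren quadratischen Formen einer
nicht-quadratischen Diskriminante}, Dissertation, G\"ottingen, 1912.

\bibitem{BT} M.~V.~Berry and M.~Tabor, \emph{Level clustering in the regular
spectrum}, Proc. Roy. Soc. London Ser. A \textbf{356} (1977), 375--394.

\bibitem{CK} R.~D.~Connors and J.~P.~Keating, \emph{Two-point spectral
correlations for the square billiard}, J. Phys. A \textbf{30} (1997), 1817--1830.

\bibitem{DDNS} C.~David, L.~Devin, J.~Nam and J.~Schlitt, \emph{Lemke Oliver and
Soundararajan bias for consecutive sums of two squares}, Math. Ann. \textbf{384}
(2022); arXiv:2105.05048.

\bibitem{Ell} P.~D.~T.~A.~Elliott, \emph{Probabilistic number theory I}, Springer,
1979.

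\bibitem{FKR} T.~Freiberg, P.~Kurlberg and L.~Rosenzweig, \emph{Poisson
distribution for gaps between sums of two squares and level spacings for toral
point scatterers}, Commun. Number Theory Phys. \textbf{11} (2017), 837--877;
arXiv:1701.01157.

\bibitem{FI} J.~Friedlander and H.~Iwaniec, \emph{Opera de cribro}, Amer. Math.
Soc. Colloq. Publ. 57, 2010.

\bibitem{Gal} P.~X.~Gallagher, \emph{On the distribution of primes in short
intervals}, Mathematika \textbf{23} (1976), 4--9.

\bibitem{Hei} J.~Heimrath, \emph{Poisson statistics for values of binary quadratic
forms in short intervals}, arXiv:2611.32160.

\bibitem{HR} H.~A.~Helfgott and M.~Radziwi\l\l, \emph{Expansion, divisibility and
parity}, arXiv:2103.06853.

\bibitem{Hoo} C.~Hooley, \emph{On the intervals between numbers that are sums of
two squares}, Acta Math. \textbf{127} (1971), 279--297.

\bibitem{KT} J.~Katz and L.~Trevisan, \emph{On the efficiency of local decoding
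procedures for error-correcting codes}, Proc. 32nd ACM Symposium on Theory of
Computing (2000), 80--86.

\bibitem{KK} N.~Kimmel and V.~Kuperberg, \emph{Positive density for consecutive
runs of sums of two squares}, J. Inst. Math. Jussieu \textbf{24} (2025),
1995--2046.

\bibitem{Lan} E.~Landau, \emph{\"Uber die Einteilung der positiven ganzen Zahlen
in vier Klassen nach der Mindestzahl der zu ihrer additiven Zusammensetzung
erforderlichen Quadrate}, Arch. Math. Phys. (3) \textbf{13} (1908), 305--312.

\bibitem{MR} K.~Matom\"aki and M.~Radziwi\l\l, \emph{Multiplicative functions in
short intervals II}, arXiv:2007.04290.

\bibitem{May} J.~Maynard, \emph{Sums of two squares in short intervals}, in:
Analytic number theory, Springer, 2015, 253--273.

\bibitem{Odo} R.~W.~K.~Odoni, \emph{On the norms of algebraic integers},
Mathematika \textbf{22} (1975), 71--80.

\bibitem{OAI} OpenAI, \emph{Ordinary two-point correlations of multiplicative
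functions}, preprint, September 2026.

\bibitem{Pil} C.~Pilatte, \emph{Improved bounds for the two-point logarithmic
Chowla conjecture}, arXiv:2310.19357.

\bibitem{RT} P.~Raghavendra and N.~Tan, \emph{Approximating CSPs with global
cardinality constraints using SDP hierarchies}, Proc. 23rd ACM--SIAM Symposium on
Discrete Algorithms (2012), 373--387.

\bibitem{RU} Z.~Rudnick and H.~Uebersch\"ar, \emph{On the eigenvalue spacing
distribution for a point scatterer on the flat torus}, Ann. Henri Poincar\'e
\textbf{15} (2014), 1--27.

\bibitem{Smi} Y.~Smilansky, \emph{Sums of two squares: pair correlation and
distribution in short intervals}, arXiv:1208.2419.

\bibitem{Tao} T.~Tao, \emph{The logarithmically averaged Chowla and Elliott
conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem{TT} T.~Tao and J.~Ter\"av\"ainen, \emph{The structure of correlations of
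multiplicative functions at almost all scales, with applications to the Chowla and
Elliott conjectures}, Algebra Number Theory \textbf{13} (2019), 2103--2150.

\bibitem{Wal} M.~N.~Walsh, \emph{Shifted convolutions of divisor functions},
arXiv:2610.40439.

\end{thebibliography}

\end{document}
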